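# An arithmetic Riemann–Roch theorem for Hilbert modular varieties and cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define the holomorphic analytic torsion of the bundles of cusp forms of parallel weight on the non-compact Hilbert modular variety of a totally real field of degree $g\ge3$, and we prove the arithmetic Riemann–Roch theorem for it. The formula is that of Gillet–Soulé, written with the logarithmic cotangent bundle and read in the theory of Burgos–Kramer–Kühn. The cusps contribute no correction term. As an application, the arithmetic Hilbert–Samuel function of cusp forms of weight $k$ is determined up to $O(e^{-c\sqrt k})$.

## 1. Introduction

The arithmetic Riemann–Roch theorem of Gillet and Soulé [GS] computes the covolume of the cohomology of a hermitian bundle. Let $\mathcal Y$ be smooth and projective over $\mathbb Z$, with a Kähler metric and a hermitian line bundle $\bar L$. In adjoint form the theorem reads
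$$\widehat\chi(K\otimes L)-\tfrac12T=\widehat{\deg}\big(\widehat{\rm ch}(\bar L)\,{\rm Td}^A(\bar\Omega)\big).\tag{1.1}$$
Here $\widehat\chi$ is the arithmetic degree of the determinant of cohomology for the $L^2$ metric, and $T=\sum(-1)^{q+1}q\,\zeta_q'(0)$ is the analytic torsion. We have put ${\rm Td}^A(\bar E)=\widehat{\rm Td}(\bar E)+a({\rm Td}(E)R(E))$, where $R$ is the $R$-genus.

On a non-compact Shimura variety the natural metrics are singular along the boundary. Burgos, Kramer and Kühn [BKK1, BKK2] defined arithmetic characteristic classes for such metrics. Berman and Freixas [BF] proved the arithmetic Hilbert–Samuel theorem for them, and more generally for semi-positive metrics of finite energy. This gives the leading term of the covolume of lattices of cusp forms, which they evaluated for Hilbert modular surfaces using [BBK]. They point out that the exact formula (1.1) has no counterpart in this setting, because the torsion is not defined.

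To our knowledge, the extensions of (1.1) to cusps in the literature all concern curves; see Freixas [Fr1, Fr2], Freixas–von Pippich [FP] and Finski [Fi]. Freixas and Sankaran [FS] work with compact twisted Hilbert modular surfaces, to which (1.1) applies directly. Müller and Rochon [MR] treat the analogous problem for real analytic torsion in $\mathbb Q$-rank one.

In this article we prove the exact formula for Hilbert modular varieties of every dimension $g\geq 3$. Let $F$ be totally real of degree $g\ge3$. Let $X$ be the set of complex points of the Shimura variety of ${\rm GL}_2/F$ at a sufficiently small level. Let $\mathcal X\to{\rm Spec}\,\mathbb Z[1/N]$ be a smooth projective toroidal compactification, with strict normal crossings boundary $D$, where $N$ is divisible by the level and the discriminant [Ra, Ch, Dim, Dia].

We give $X$ the Poincaré metric $\sum|dz_j|^2/y_j^2$, and $\omega=K(D)$ the Petersson metric $\|dz_1\cdots dz_g\|=\prod4\pi|y_j|$. Fix an integer $\kappa\ge1$. The sections of $K\otimes\omega^\kappa$ are the cusp forms of parallel weight $2\kappa+2$. Let $\Box_q$ be the Dolbeault Laplacians of this bundle on the complete manifold $X$. Their heat operators are not of trace class.

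**Theorem 1.1.** *For $t>0$ the integral*
$$\int_X\sum_q(-1)^{q+1}q\;{\rm tr}\,e^{-t\Box_q}(x,x)\,dx,$$
*taken as a limit over the standard truncations of the cusps, converges. Its Mellin transform, divided by $\Gamma(z)$, continues meromorphically and is regular at $z=0$.*

We define the torsion $T(X,\kappa)$ to be the derivative of this function at $0$.

**Theorem 1.2.** *In $\mathbb R/\sum_{p\mid N}\mathbb Q\log p$ one has*
$$\widehat\chi(\mathcal X,K\otimes\omega^\kappa)_{\rm Pet}-\tfrac12T(X,\kappa)=\widehat{\deg}\big(\widehat{\rm ch}(\bar\omega^\kappa)\,{\rm Td}^A(\bar\Omega(\log D))\big).$$

The higher cohomology groups are finite, so the first term is the arithmetic degree of the lattice of cusp forms plus $\sum_{q\ge1}(-1)^q\log\#H^q$. The indeterminacy at $N$ comes only from the model. The underlying identity of Quillen metrics is an equality of real numbers (Theorem 5.2).

**Corollary 1.3.** *Let $\tau_{\mathbb H}(\kappa)$ be the torsion per unit area of $K^{\kappa+1}$ on the hyperbolic plane. As $\kappa\to\infty$,*
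$$T(X,\kappa)=g\,{\rm vol}(X)\Big(\frac{2\kappa+1}{4\pi}\Big)^{g-1}\tau_{\mathbb H}(\kappa)+O(e^{-c\sqrt\kappa}).$$

Thus $\widehat\chi$ is the sum of a polynomial in $\kappa$, a universal function times the volume, and an error $O(e^{-c\sqrt\kappa})$. The leading term of the polynomial is the height that appears in [BF].

The proof has two parts. We first close the cusps by smooth toric caps. A spectral gap makes the torsion nearly local, and the failure of the formula becomes a sum of constants attached to the caps.

We then evaluate these constants without analysing the Laplacian on a cap. Take the lattice points of a fractional ideal of $F$ in a box with sides about $e^R$. They define a *projective toric variety*, which contains of the order of $R^{g-1}$ copies of each cap. We apply (1.1) to it, average over the box, and divide by $R^{g-1}$. Three explicit terms remain, and they vanish because the unit group has rank at least two.

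The averaging is a Følner argument for the unit group, of the kind used to approximate $L^2$ invariants. The use of convex hulls of lattice points to resolve cusps is classical [Hi, AMRT]. Our lattice point estimates follow the dyadic method of Skriganov [Sk]. The cancellation between components is the arithmetic counterpart of that of the cusp terms in Shimizu's dimension formula [Sh].

We treat parallel weights only, and the whole Shimura variety rather than one connected component. We make no claim for $g\le2$ or for other groups.

Section 2 collects heat kernel estimates. Section 3 constructs the toric varieties. Section 4 computes the contribution of a cusp, and Section 5 proves the theorems.

## 2. Heat kernels and torsion densities

**2.1.** A *datum* is a complete Kähler manifold of dimension $g$ with a smooth hermitian line bundle $L$. Let $\Delta_q=2\Box_q$ act on $L$-valued $(g,q)$-forms, and let $k^q_t$ be the kernel of $e^{-t\Delta_q}$. The datum has *gap* $a>0$ if $\Delta_q\ge a$ for all $q\ge1$. Put
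$$\theta(x,t)=\sum_q(-1)^{q+1}q\,{\rm tr}\,k_t^q(x,x),\qquad \mathcal Mf=\frac d{dz}\Big|_{z=0}\frac1{\Gamma(z)}\int_0^\infty f(t/2)\,t^{z-1}dt.$$
The *torsion density* is $\tau=\mathcal M\theta$. For a compact datum with a gap, $T=\int\tau$.

We write $f=\mathcal O(\epsilon)$ if $|f(t)|\le C\epsilon\,e^{-c(t+1/t)}$ for all $t>0$. Then $\mathcal Mf=O(\epsilon)$.

A datum is *$H$-tame* at $z$ if the curvatures of the metric and of $L$, with sufficiently many derivatives, are bounded by $H\ge1$ on $B(z,2)$. No bound on the injectivity radius is required. In this case, for $r\ge r_0>0$ and $q\geq1$,
$$\|\nabla_z^jk_t^q(z,\cdot)\|_{L^2(\{d(z,\cdot)\ge r\})}\le CH^C\,{\rm vol}(B(z,1))^{-1/2}\,e^{-\frac9{10}(at+r^2/4t)}.\tag{2.1}$$
This follows from the Davies–Gaffney inequality
$$\|1_Ae^{-t\Delta_q}1_{A'}\|\le e^{-at-d(A,A')^2/4t}$$
and parabolic regularity on a local cover at $z$; see [Da, CGT]. Regularity in the second variable gives the corresponding pointwise bound.

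**2.2. Locality.**

**Lemma 2.1.** *Suppose two data with gap $a$ agree on a neighbourhood of the support of a cutoff function $\xi$, closed in both manifolds. Assume $\xi$ has bounded derivatives. Assume that $A={\rm supp}\,d\xi$ is $H$-tame and covered by $n$ unit balls. If $E\subset\{\xi=1\}$ and $d(E,A)\ge r\ge r_0$, then*
$$\int_E|\theta-\theta'|=\mathcal O(nH^Ce^{-cr}).$$
*The same holds modulo a discrete group acting freely on the whole situation.*

*Proof.* For $x\in E$, Duhamel's formula expresses $k_t(x,x)-k'_t(x,x)$, up to sign, as
$$\int_0^t\!\!\int_Ak_s(x,z)\,[\Delta,\xi]\,k'_{t-s}(z,x)\,dz\,ds.$$
Integrate over $x\in E$, and apply Cauchy–Schwarz and (2.1) to both kernels. Then use $\int_A{\rm vol}(B(z,1))^{-1}dz\le CH^Cn$. In the presence of a group, first unfold the integral in $x$ and fold the one in $z$. ∎

Nothing is assumed about the geometry of $E$. We will also use that $\tau$ is bounded on families of bounded geometry with a uniform gap, and is continuous under pointed smooth convergence within them. Indeed, the small time expansion is uniform, the kernels converge for fixed $t$ by finite propagation speed, and the gap controls large $t$.

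**2.3. A criterion for a gap.**

**Lemma 2.2.** *Let $D$ be a divisor whose complement carries a complete Kähler metric. Let $\rho\ge0$ be smooth off $D$, and suppose that there the curvature of $h_Le^\rho$ is at least $a$ times the Kähler form. Suppose*
$$\int|f|^2e^\rho\le A\|f\|^2$$
*for all $f$ in the spectral subspace $[0,a]$ of $\Delta_q$, $q\ge1$. Then the datum has gap $ca/A$.*

*Proof.* Let $f$ be $\bar\partial$-closed with spectrum in $[0,\epsilon]$, where $\epsilon\le a$. By [De, Thm. 4.1] we can solve $\bar\partial v=f$ off $D$ with $\|v\|^2\le (CA/a)\|f\|^2$. The equation extends across $D$. Hence
$$\|f\|^2=\langle\bar\partial^*f,v\rangle\le(C\epsilon A/a)^{1/2}\|f\|^2,$$
and $f=0$ if $\epsilon<a/(CA)$. For arbitrary $f$ with spectrum in $[0,\epsilon]$, apply this first to $\bar\partial f$ and then to $f$. ∎

## 3. Toric varieties attached to boxes

**3.1.** Put $\lambda=2\kappa$. Fix a lattice $M\subset F\subset\mathbb R^g$, its dual $\Lambda$, and a finite index group $V$ of totally positive units preserving $M$.

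By Dirichlet's theorem, every positive diagonal matrix of determinant one is an element of $V$ times a bounded matrix. Hence every axis-parallel box of sufficiently large volume contains a point of $\Lambda$. Also, a centred box of volume $v$ contains $O(v)$ non-zero points of $M$. Summing dyadically gives, for $A\ge2$ and $v=\prod d_j\ge c$,
$$\sum_{n\in M\setminus0}\prod_j(1+|n_j|d_j)^{-A}\le Cv^{1/2-A}.\tag{3.1}$$

The torus $\mathbb C^g/M$ has characters $\chi^m=e^{2\pi i\langle m,z\rangle}$, $m\in\Lambda$. With $\eta=-4\pi\,{\rm Im}\,z$ we have $|\chi^m|^2=e^{\langle m,\eta\rangle}$. A strictly convex function $u(\mu)$ has a Legendre transform $\psi(\eta)$, where $\eta=\nabla u(\mu)$, and defines the Kähler form $4\pi\,dd^c\psi$. The moment map $\mu$ sends $(dd^c\psi)^g/g!$ to the Lebesgue measure $d\mu$ for which $\Lambda$ has covolume one. A hermitian metric on a line bundle is written $e^{-\varphi}$, and $\varphi$ is its *potential*.

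**3.2. The product geometry.** A *box* $B$ is either a translated open orthant, or a bounded product of open intervals with sufficiently large volume. Let $1/d_j(\mu)$ be the sum of the inverse distances from $\mu_j$ to the finite endpoints of the $j$-th interval. Put
$$\sigma=\sigma_B=-\sum_j\log d_j,\qquad u_B=\sigma_B-g.$$
Up to a constant, $u_B$ is the sum of the functions $-\log|\mu_j-a|$ over the finite endpoints $a$.

Let $W_B$ be the datum defined by $u_B$ and the potential $\lambda\psi_B$. It has gap $\lambda$ by the Nakano inequality, and $\sigma$ is $\sqrt g$-Lipschitz on it. For the orthant $C_\varepsilon$ with corner $0$ and signs $\varepsilon\in\{\pm\}^g$ we have $\mu_j=1/(4\pi y_j)$ and $\psi_B=-\sigma$. Thus $W_{C_\varepsilon}$ is $M\backslash\prod\varepsilon_j\mathbb H$, with the Poincaré and Petersson metrics.

A *cell* of $B$ is a region where each $d_j$ lies in a given dyadic interval and each $\mu_j$ has a given nearest endpoint. Its Lebesgue measure is comparable to $e^{-\sigma}$. If the sides of $B$ lie in $[e^R,2e^R]$, the number of cells meeting $\{\sigma=s\}$ is $O((R+\max(s,0))^{g-1})$.

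Let $\tilde\theta_B$ and $\tilde\tau_B$ be the densities of the universal cover of $W_B$. This cover is a product of surfaces of bounded geometry. On each factor, for $q=0,1$ and $d=d(x,x')\ge r_0$,
$$|k^q_t(x,x')|\le C\lambda^C\exp\big(-\tfrac34\sqrt\lambda\,d-c/t-cqt\big).\tag{3.2}$$
For $q=1$ this follows from (2.1). For $q=0$, integrate $\partial_te^{-t\Delta_0}=-2\bar\partial^*e^{-t\Delta_1}\bar\partial$ in $t$. The same bounds hold for derivatives. For $d\le r_0$ the kernels are $O(\lambda^C(1+1/t)e^{-cqt})$.

Let $a_t,b_t$ be the kernels $k^1_t$ and $k^0_t-k^1_t$ of a factor, evaluated between a point and a real translate of it. Then
$$\theta_{W_B}-\tilde\theta_B=\sum_{n\in M\setminus0}\sum_ja_t(n_j)\prod_{l\ne j}b_t(n_l).\tag{3.3}$$
The unit translation field on the $j$-th factor has length $4\pi(\partial_j^2u_B)^{-1/2}\asymp d_j$, and the logarithm of this length is $1$-Lipschitz. So a translation by $n_j$ moves a point by a distance $d$ with $e^{d/2}\ge1+c|n_j|d_j$. Since $\frac34\sqrt\lambda>1$, (3.1) and (3.2) give
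$$\theta_{W_B}-\tilde\theta_B=\mathcal O(e^{3\sigma/2})\quad\text{where }\sigma\le C.\tag{3.4}$$

**3.3. Polytopes.**

**Lemma 3.1.** *There is an integer $Q$ with the following property. For each integer $Y\ge1$ one can attach to every box $B$ a closed, locally polyhedral convex set $P=P_Y(B)\subset B$, with smooth normal fan, such that:*

*i. the rule commutes with $V\ltimes\Lambda$, and $P_Y(B)=Y^{-1}P_1(YB)$;*

*ii. $\partial P\subset\{|\sigma-g\log Y|\le C\}$, and $P$ contains the points where $\sigma$ is smaller;*

*iii. the vertices lie in $(QY)^{-1}\Lambda$, and modulo $V\ltimes\Lambda$ there are finitely many possibilities for the union of the facets through a vertex;*

*iv. if $B_n$ converges to an orthant $B$, then $P(B_n)=P(B)$ on any compact subset of $B$ for large $n$, provided the corner of $B$ avoids a certain null set which does not contain $0$;*

*v. distinct $V$-equivalent facets of $P(C_\varepsilon)$ are disjoint.*

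*Proof.* It suffices to treat $Y=1$. Let $P_0$ be the closed convex hull of the points of $\Lambda\cap B$ where $\prod d_j\ge\pi$. This inequality defines a convex set.

Suppose $\prod d_j(\mu)$ is large. The box $\mu+\prod[-d_j/2,d_j/2]$ then lies in that set, and each of its $2^g$ open corner sub-boxes contains a lattice point. So $\mu$ is interior to $P_0$. Hence $\sigma$ is bounded on $\partial P_0$.

If $\mu,\mu'$ lie on one face, then $\sigma(\mu)+\sigma(\mu')-2\sigma(\frac{\mu+\mu'}2)\le C$. Each term $-\log|\mu_j-a|$ contributes non-negatively to this quantity. Therefore $|\mu_j-\mu'_j|\le Cd_j(\mu)$. By an element of $V\ltimes\Lambda$ we can move any vertex to $0$ and make all $d_j\asymp1$ there. The faces through it then lie in a fixed bounded set. This proves i–iii for $P_0$.

Property iv holds for $P_0$ whenever no lattice point of the limit orthant has $\prod d_j=\pi$. In that case the sets of lattice points converge locally, and the faces have bounded size. The corner $0$ is allowed, because norms are rational.

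It remains to resolve. Apply functorial resolution [Ko, Thm. 3.36] to the finitely many affine toric varieties given by the vertex cones, and follow it by barycentric subdivision. The resulting modification is toric and projective. A combination of the successive exceptional divisors gives a relatively ample divisor, compatible with all toric isomorphisms between open subsets. Perturb the support function of $P_0$ by $1/Q$ times the support function of this divisor. By finiteness one large $Q$ works everywhere, and i–iv persist. Adjacent rays of a barycentric subdivision come from cones of different dimensions, which gives v. ∎

**3.4. The capped geometry.** Write
$$P=\{\mu:\ \ell_i(\mu)=\langle n_i,\mu\rangle-p_i\ge0\text{ for all }i\},$$
with $n_i\in M$ primitive. Fix a convex function $\vartheta$ on $[0,\infty)$ that vanishes on $[1/(3Q),\infty)$, with $\vartheta(\ell)-\ell\log\ell$ smooth. Put
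$$u_P=u_B+Y^{-1}\sum_i\vartheta(Y\ell_i).$$
The $i$-th term is supported in the *slab* $\{Y\ell_i\le1/(3Q)\}$ of $P$. By Lemma 3.1 iii, two slabs meet only if their facets do.

The function $u_P$ satisfies Guillemin's boundary conditions [Ab]. It therefore defines a smooth Kähler manifold $Z$ with moment image $P$ and boundary divisors $D_i$. If $B$ is bounded, $Z$ is the projective toric variety of $P$. If $B=C_\varepsilon$, it is the usual toroidal partial compactification of $W_B$. Outside the slabs, $Z$ and $W_B$ agree.

We metrize $\mathcal O(D_i)$ by $|s_i|^2=\exp\vartheta'(Y\ell_i)\le1$. This function equals $1$ outside the $i$-th slab. Let $b_i\in[0,1)$ be the fractional part of $\lambda p_i$. We give $L=\mathcal O(-\sum\lfloor\lambda p_i\rfloor D_i)$ the smooth metric with potential
$$\varphi=\lambda\psi_P-\sum_ib_i\log|s_i|^2+w.\tag{3.5}$$
Here $w$ is an auxiliary smooth function of $\mu$. It is supported where $\sigma$ is bounded, and it is uniformly bounded together with its derivatives.

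Until the end of Section 4, constants may depend on $Y$, $\lambda$ and the bounds for $w$, but not on $B$. By Lemma 3.1, the data $Z$ have uniformly bounded geometry.

They also have a uniform gap. For $w=0$, apply Lemma 2.2 with $\rho=-\sum b_i\log|s_i|^2$. The complement of $D$ is Stein. Since $b_i\le1-1/(QY)$, the function $e^\rho$ is uniformly locally integrable, and local elliptic estimates give the hypothesis. A bounded $w$ changes the $L^2$ estimate for $\bar\partial$ by a bounded factor, so it preserves the gap.

For $m\in\Lambda$ interior to $\lambda P$, multiplying $\chi^m$ by the integral generator of the invariant $g$-forms gives a section of $K\otimes L$. Its squared norm is a fixed constant times $\int e^{\langle m,\eta\rangle-\varphi}d\eta$. Let $e_Z(m)$ be minus the logarithm of the norm. Define $e_B(m)$, for all real $m\in\lambda B$, in the same way from $\lambda\psi_B$.

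**Lemma 3.2.** *Let $\varphi\ge\varphi^\flat-C_0$ with $\varphi^\flat$ convex. Suppose $\varphi=\varphi^\flat=\lambda\psi_B$ on $U=\nabla u_B(\{\sigma\le s\})$. If $s-\sigma(m/\lambda)$ is large, then*
$$\int_{U^c}e^{\langle m,\eta\rangle-\varphi}d\eta\le C\exp\big(-c\,e^{(s-\sigma(m/\lambda))/g}\big)\int_Ue^{\langle m,\eta\rangle-\varphi}d\eta.$$
*The constants depend only on $g,\lambda,C_0$.*

*Proof.* Put $f=\lambda\psi_B-\langle m,\cdot\rangle$. At $\eta=\nabla u_B(\mu)$ one has
$$f-\min f=\lambda\sum_a(r_a-1-\log r_a),\qquad r_a=\frac{m_j/\lambda-a}{\mu_j-a},$$
the sum being over the finite endpoints. So $\{f\le\min f+t\}\subset U$ for $t=c\,e^{(s-\sigma(m/\lambda))/g}$.

Consider a ray from the minimum which leaves this sublevel set at radius $r_1$. By convexity, $\varphi^\flat-\langle m,\cdot\rangle-\min f$ is at most $tr/r_1$ for $r\le r_1$, and at least $tr/r_1$ for $r\ge r_1$. Integrate in polar coordinates. ∎

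**3.5. The interior of the box.** Fix a smooth function $\xi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put $\xi_s=\xi(\sigma+s)$.

**Proposition 3.3.** *Let the sides of $B$ lie in $[e^R,2e^R]$. For $s\ge s_0$,*
$$\sum_m(1-\xi_s)(m/\lambda)\,e_Z(m)-\lambda^g\!\int_B(1-\xi_s)\,e_B(\lambda\mu)\,d\mu=O(R^{g-1}e^{-cs}),$$
$$\int_{\sigma\le-s}|\theta_Z-\tilde\theta_B|=\mathcal O(R^{g-1}e^{-cs}).$$
*For $B=C_\varepsilon$ and $V$-invariant $w$, the same holds modulo $V$, without the factor $R^{g-1}$.*

*Proof.* By Lemma 3.2 we may replace $e_Z$ by $e_B$. For the unit interval one has
$$\psi(\eta)=\max(\eta,0)-\log(1+|\eta|)+O(1).$$
It follows that $e_B(\lambda\mu)=-\frac{\lambda+1}2\sigma+O(1)$. The derivatives of $e_B$ are cumulants of the integrand, so the $n$-th derivative in $\mu_j$ is $O(d_j^{-n})$.

Now take a smooth partition of unity adapted to the cells, and apply Poisson summation to each piece. By (3.1), a cell of volume $v$ gives an error $O(1/v)$. Summing over the cells proves the first estimate.

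For the second, compare $Z$ with $W_B$ by Lemma 2.1, using a layer on which $\sigma$ is bounded. This layer is covered by $O(R^{g-1})$ unit balls. Then use (3.4). ∎

## 4. The contribution of a cusp

**4.1. Separating the boundary in (1.1).** Let $\mathcal Y$ have a relative strict normal crossings divisor $D=\sum D_i$. Choose smooth metrics on $\Omega(\log D)$ and on the $\mathcal O(D_i)$, and let $\hat D_i$ be the resulting arithmetic classes.

Let $\mathcal E$ be the fibre product of $\Omega(\log D)$ and $\bigoplus_i\mathcal O e_i$ over $\bigoplus\mathcal O_{D_i}$. There are exact sequences
$$0\to\Omega\to\mathcal E\to\textstyle\bigoplus\mathcal O\to0,\qquad0\to\bigoplus\mathcal O(-D_i)\to\mathcal E\to\Omega(\log D)\to0.$$
Declare the smooth sections $(\partial\log|s_i|^2,e_i)$ of $\mathcal E$ to be orthonormal and orthogonal to $\Omega$. Where $|s_i|=1$, the $i$-th summand splits off orthogonally from both sequences.

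Thus ${\rm Td}^A(\bar\Omega)$ and ${\rm Td}^A(\bar\Omega(\log D))\prod{\rm Td}^A(\bar{\mathcal O}(-D_i))$ differ by a locally determined Bott–Chern form. This form vanishes on open sets where all $|s_i|=1$ and the two cotangent metrics agree.

Write $\hat c_1(\bar L)=\bar L_0+\sum b_i\hat D_i+a(w)$ and put
$$G(x)=e^{\bar L_0}\prod_ie^{b_ix_i}\,{\rm Td}(-x_i)\big(1+a(1)R(-x_i)\big),\qquad G_i=\int_0^1(\partial_iG)(t\hat D)\,dt.$$
Since $G(\hat D)=e^{\bar L_0}+\sum\hat D_iG_i$, we obtain
$$\widehat{\deg}\big(\widehat{\rm ch}(\bar L){\rm Td}^A(\bar\Omega)\big)=\widehat{\deg}\big(e^{\bar L_0}{\rm Td}^A(\bar\Omega(\log D))\big)+\sum_ic_i+\int\alpha,\tag{4.1}$$
where $c_i=\widehat{\deg}(\hat D_iG_i\,{\rm Td}^A(\bar\Omega(\log D)))$. The locally determined form $\alpha$ collects the Bott–Chern form above and the terms involving $w$.

The number $c_i$ is an intersection number on $D_i$ plus an integral against $\log|s_i|^2$. For $Z$ it depends only on the data on the $i$-th slab, so it makes sense even when $B$ is an orthant.

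**4.2. The defect measure.** On $Z$ we have $\Omega(\log D)=\Lambda\otimes\mathcal O$. We make the $dz_j$ orthogonal, with the norms they have on $W_B$, regarded as functions of $\mu$. These norms are smooth on $Z$.

Their squares are proportional to $e^{-f_j}$, where $f_j=-\log\partial_j^2u_B+{\rm const}$. Normalize the constant so that the metric with all $f_j=0$ gives $\Lambda$ covolume one. Then the $a(f_j)$ are arithmetic Chern roots. Write
$${\rm Td}(x)-1=\tfrac12\sum x_j+\sum x_jx_lH_{jl}(x).$$
Integrating by parts, we get ${\rm Td}^A(\bar\Omega(\log D))=1+a(\gamma_P)$ with
$$\gamma_P=\tfrac12\sum_jf_j-\sum_{j,l}df_j\wedge d^cf_l\wedge H_{jl}(dd^cf).$$
A unit changes the $f_j$ by constants whose sum is zero. So the formation of $\gamma_P$ commutes with $V$.

By (3.5), $\bar L_0$ is the toric $\mathbb Q$-divisor of $\lambda P$ with potential $\lambda\psi_P$. For bounded $B$, the toric height formula [BPS, Thm. 5.2.5] reads
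$$\widehat{\deg}\,\bar L_0^{g+1}/(g+1)!=-\tfrac12\lambda^{g+1}\int_Pu_P\,d\mu.$$
Hence the first term on the right of (4.1) is $\int_Z\nu_P$, where
$$\nu_P=-\tfrac12\lambda^{g+1}u_P\frac{(dd^c\psi_P)^g}{g!}+\tfrac12\big[\gamma_P\wedge e^{\lambda dd^c\psi_P}\big]^{\rm top}.$$
Define $\gamma_B$ and $\nu_B$ on $W_B$ by the same formulas.

Let $o_i$ be the barycentre of the $i$-th facet. We define two signed measures on $B$:
$$\mathfrak m'_B=\sum_{m}e_Z(m)\,\delta_{m/\lambda}-\sum_ic_i\,\delta_{o_i}-\mu_*\big(\tfrac12\tau_Z\,dx+\nu_P+\alpha\big),$$
$$\mathfrak m''_B=\lambda^ge_B(\lambda\mu)\,d\mu-\mu_*\big(\tfrac12\tilde\tau_B\,dx+\nu_B\big).$$
The *defect measure* is $\mathfrak m_B=\mathfrak m'_B-\mathfrak m''_B$. It has the following properties.

* Its formation commutes with $V\ltimes\Lambda$.
* Its total variation on a cell is bounded in terms of the values of $\sigma$ there. It is $O(\sigma e^{-\sigma})$ for large $\sigma$, where only $\mathfrak m''_B$ is present.
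* In the situation of Lemma 3.1 iv, $\mathfrak m_{B_n}\to\mathfrak m_B$ weakly, provided the functions $w$ converge.

For the torsion densities, the last two properties follow from §2.2. For $e_Z$ they follow by dominated convergence. For the other terms they follow from the local formulas.

**Lemma 4.1.** *If the sides of $B$ lie in $[e^R,2e^R]$ and $s\ge s_0$, then*
$$\int\xi_s\,d\mathfrak m_B=O(R^{g-1}e^{-cs}).$$

*Proof.* The monomials interior to $\lambda P$ form an orthogonal $\mathbb Z$-basis of $H^0(Z,K\otimes L)$. The higher cohomology vanishes over $\mathbb Z$, by the toric Kawamata–Viehweg theorem in all characteristics [Mu]. So (1.1) and (4.1) say exactly that $\mathfrak m'_B(B)=0$.

By Proposition 3.3, $\int(1-\xi_s)\,d\mathfrak m_B=O(R^{g-1}e^{-cs})$. Taking $s=s_0$ and counting cells gives $\mathfrak m''_B(B)=O(R^{g-1})$.

On the other hand, rescaling the sides changes the density of $\mathfrak m_B''$ only through additive constants in $u_B$, $e_B$ and $\sum f_j$. These constants are multiples of $\log{\rm vol}(B)$. Thus
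$$\mathfrak m''_B(B)={\rm vol}(B)\,\big(A_0+A_1\log{\rm vol}(B)\big),$$
with $A_0,A_1$ independent of $B$. Since ${\rm vol}(B)\asymp e^{gR}$, both constants vanish. So $\mathfrak m_B(B)=0$, and the lemma follows. ∎

**4.3. Averaging over boxes.** The next statement is the main step of the proof.

**Theorem 4.2.** *Choose any $V$-invariant function $w_\varepsilon$ as in (3.5) on each orthant $C_\varepsilon$. Then*
$$\lim_{s\to\infty}\ \sum_\varepsilon\int_{C_\varepsilon/V}\xi_s\,d\mathfrak m_{C_\varepsilon}=0.$$

*Proof.* Fix $s$ and call the summands $I_\varepsilon$. Choose a smooth function $\varpi\ge0$ on $(\mathbb R^\times)^g$, homogeneous of degree zero and compactly supported modulo dilations, with $\sum_{\gamma\in V}\varpi\circ\gamma=1$. Put
$$J_\varepsilon=\int_{\mathbb R^g/\Lambda}\Big(\int\varpi(\mu-v)\,\xi_s\,d\mathfrak m_{v+C_\varepsilon}\Big)dv,$$
where $w=0$ and $dv$ is the Haar probability measure.

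Let $B$ have independent random sides, uniform in $[e^R,2e^R]$. Let $v_\varepsilon$ be the corner at which $B$ looks like $v_\varepsilon+C_\varepsilon$. We position $B$ in one of two ways.

(a) One corner is uniformly distributed modulo $\Lambda$, and $w=0$.

(b) A given corner $v_{\varepsilon_0}$ is $0$, and $w=w_{\varepsilon_0}\sum\varpi\circ\gamma$. The sum is over the $\gamma$ for which all $\gamma_je^R$ exceed a large constant.

On the part of $B$ nearest to $v_\varepsilon$, split $\int\xi_s\,d\mathfrak m_B$ by the partition of unity $\varpi(\gamma(\mu-v_\varepsilon))$. Fix a large $A$, and call $\gamma$ *good* if $\gamma_je^R\ge A$ for all $j$. The logarithms of the good units are the lattice points of a simplex. Their number is $(c_V+o(1))R^{g-1}$, with $c_V>0$ independent of $A$ and $\varepsilon$. By counting cells, the other units contribute $O_{A,s}(R^{g-2})$.

For a good $\gamma$, equivariance identifies the corresponding term with the integral of $\varpi(\mu-\gamma v_\varepsilon)\xi_s$ against $\mathfrak m_{\gamma B}$ near the corner $\gamma v_\varepsilon$. All sides of $\gamma B$ are at least $A$. Let $A\to\infty$.

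If the corner is pinned at $0$, the term tends to $I_{\varepsilon_0}$, by the continuity of $\mathfrak m$.

Any other corner is either uniformly distributed already, or has an independent summand which is uniform on an axis-parallel segment of length at least $A$. No non-zero element of $M$ has a vanishing coordinate. So the non-trivial Fourier coefficients of the law of $\gamma v_\varepsilon$ modulo $\Lambda$ tend to zero. The terms are bounded, and by Lemma 3.1 iv they are continuous at almost every limit orthant. Hence their expectation tends to $J_\varepsilon$. Both limits are uniform in $R$ and in the good $\gamma$.

Take expectations in Lemma 4.1 and divide by $c_VR^{g-1}$. Let $R\to\infty$ and then $A\to\infty$. Cases (a) and (b) give
$$\sum_\varepsilon J_\varepsilon=O(e^{-cs}),\qquad I_{\varepsilon_0}+\sum_{\varepsilon\ne\varepsilon_0}J_\varepsilon=O(e^{-cs}).$$
Therefore $I_{\varepsilon_0}=J_{\varepsilon_0}+O(e^{-cs})$ for every $\varepsilon_0$. Summing over $\varepsilon_0$ proves the theorem. ∎

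**4.4. Three cancellations.** The hypothesis $g\ge3$ enters here. We let $V$ act on $W_\varepsilon=W_{C_\varepsilon}$ by maps $z\mapsto\gamma z+b_\gamma$ with $b_\gamma\in F$, as it does at a cusp.

**Lemma 4.3.** *i. Give $W_\varepsilon$ the Poincaré metric and a potential $\Phi(\psi_B)$, where $\Phi'$ and its derivatives are bounded. Then $\theta_{V\backslash W_\varepsilon}$ and $\theta_{W_\varepsilon}$ have the same integral over each real torus fibre.*

*ii. For the Petersson metric and every $t>0$, the following integrals converge absolutely, and*
$$\sum_\varepsilon\int_{W_\varepsilon/V}(\theta_{W_\varepsilon}-\tilde\theta)=0.$$

*iii. One has*
$$\lim_{s\to\infty}\sum_\varepsilon\Big(\sum_{m\in(\Lambda\cap C_\varepsilon)/V}\xi_s(m/\lambda)\,e_{C_\varepsilon}(m)-\lambda^g\!\int_{C_\varepsilon/V}\xi_s\,e_{C_\varepsilon}(\lambda\mu)\,d\mu\Big)=0.$$

*Proof.* i. The difference is a sum over $\gamma\ne1$ of kernels evaluated at $(x,\gamma x)$. Expand them in Fourier series along the fibres. Since $\gamma m\ne m$ for $m\ne0$, only the zero mode survives integration.

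On the zero mode, the Dolbeault complex is the weighted de Rham complex of the Euclidean space with coordinates $\log|y_j|$. The weight depends only on $\sum\log|y_j|$. So the heat kernel is the tensor product of a kernel on a line with a scalar kernel on $\bigwedge^\bullet\mathbb R^{g-1}$, and $V$ acts by translations. The weighted supertrace vanishes, because for $g\ge3$
$$\sum_p(-1)^p\binom{g-1}p=\sum_p(-1)^pp\binom{g-1}p=0.$$

ii. In (3.3) the kernels are now functions of $n_j/y_j$, and they are the same for both signs of $y_j$. Put $\mathsf a(z)=\int a_t(r)|r|^zdr$ and $\mathsf b(z)=\int b_t(r)|r|^zdr$. These functions are holomorphic for $|{\rm Re}\,z|<1$.

On the zero mode of $\mathbb H$, both Laplacians are conjugate to $-\partial^2+(\lambda+1)^2/4$ in the variable $\log y$. So $\mathsf b(0)=0$. Poisson summation in (3.3) then shows that $\theta_{W_\varepsilon}$ decays rapidly as $\sigma\to\infty$. Together with (3.4), this gives absolute convergence.

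Insert the factor $|\prod y_j|^{-z}$, with $z>0$ small, and unfold. The sum of the integrals becomes a constant times
$$\mathsf a(z)\,\mathsf b(z)^{g-1}\sum_{n\in(M\setminus0)/V}|{\rm Nm}\,n|^{-1-z}=O(z^{g-2}).$$
Let $z\to0$ and apply dominated convergence.

iii. We have $e_{C_\varepsilon}(m)=\frac{\lambda+1}2\log|{\rm Nm}\,m|+{\rm const}$. Put
$$\zeta_\Lambda(z)=\sum_{m\in(\Lambda\setminus0)/V}|{\rm Nm}\,m|^{-z}.$$
Apply Mellin inversion to the sum. The pole at $z=1$ gives the integral, and the limit is a linear combination of $\zeta_\Lambda(0)$ and $\zeta'_\Lambda(0)$. By Hecke's theorem, $\Gamma(z/2)^g\zeta_\Lambda(z)$ has a simple pole at $0$. So $\zeta_\Lambda$ vanishes there to order $g-1\ge2$. ∎

## 5. The arithmetic Riemann–Roch theorem

**5.1. The torsion.** The Shimura variety is a finite union of quotients $\Gamma\backslash(\mathbb C\setminus\mathbb R)^g$, with $\Gamma\subset{\rm PGL}_2(F)$ neat and arithmetic. Passing to the elements of totally positive determinant replaces such a quotient by several copies of itself. For the analytic statements we may thus assume that $X$ is one such quotient, and that all determinants are totally positive.

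The cusps of $X$ then come in groups of $2^g$. Each group has a common pair $(M,V)$ and one cusp for each $\varepsilon$. A neighbourhood of that cusp is $\{\sigma\ge\sigma_0\}\subset V\backslash W_\varepsilon$.

*Proof of Theorem 1.1 and Corollary 1.3.* On the compact part of $X$, Lemma 2.1 gives $\theta_X-\tilde\theta=\mathcal O(1)$. In a cusp, the same lemma replaces $\theta_X$ by $\theta_{V\backslash W_\varepsilon}$, with an integrated error $\mathcal O(1)$. By Lemma 4.3 i we may then pass to $\theta_{W_\varepsilon}$.

By Lemma 4.3 ii, the integrals of $\theta_{W_\varepsilon}-\tilde\theta$ over $\{\sigma\ge\sigma_0\}$ converge. Their sum over $\varepsilon$ is minus the sum of the integrals over $\{\sigma\le\sigma_0\}$, which is $\mathcal O(1)$ by (3.4). Hence
$$\Theta_X(t):=\int_X\theta_X={\rm vol}(X)\,\tilde\theta(t)+\mathcal O(1).\tag{5.1}$$
This proves the theorem.

For large $\lambda$, write $\theta_X$ as a sum over $\Gamma$. After the same two cancellations, three kinds of terms remain in the error of (5.1):

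* those with $\gamma\ne1$, on the compact part;
* those with $\gamma$ outside the stabilizer of a cusp, on that cusp;
* those with $n\in M\setminus0$, on $\{\sigma\le\sigma_0\}$.

In each case the displacement is bounded below. In the second case it is also at least $c\sigma$, and at most $Ce^{C(r+\sigma)}$ elements have displacement at most $r$. By (3.1) and (3.2), the error is $\mathcal O(e^{-c\sqrt\lambda})$. Finally, $\tilde\theta=g\,a_t(0)\,b_t(0)^{g-1}$, and $b_t(0)=(\lambda+1)/4\pi$ by the $L^2$ index theorem. This proves the corollary. ∎

**5.2. Caps receding to infinity.** Let $\bar X$ be the toroidal compactification given by the normal fans of the $P_Y(C_\varepsilon)$. By Lemma 3.1 it is independent of $Y$, smooth and projective, and its boundary has strict normal crossings. The functions $u_P$ define a Kähler metric on $\bar X$, equal to the Poincaré metric outside the slabs.

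From now on $Y\to\infty$, and constants are independent of $Y$. Put
$$s=\tfrac g5\log Y,\qquad\lambda_1=s^3.$$
The slabs lie in $\{|\sigma-5s|\le C\}$, and $0<p_i\le C/Y$. So $b_i=\lambda p_i$, and the line bundle of §3.4 is $L=\omega^\kappa$.

Choose a smooth function $\Phi$ with $\Phi'\geq\lambda$ such that
$$\Phi(x)=\lambda x\ \ (x\ge-2s),\qquad\Phi'(x)=\lambda_1\ \ (x\le-3s),\qquad|\Phi''|\le\Phi'/(2g),$$
and whose derivatives are bounded by powers of $s$. This is possible because $\log\lambda_1=o(s)$. In the cusps, give $L$ the potential
$$\varphi_Y=\Phi(\psi_P)-\lambda_1\sum_ip_i\log|s_i|^2.$$
This is a smooth metric of the form (3.5), and it equals the Petersson metric where $\sigma\le2s$. Call the resulting data $\bar X_Y$ and, on the toric covers of the cusps, $Z_Y$. Since $d\psi_B\wedge d^c\psi_B\le g\,dd^c\psi_B$, we have
$$dd^c\Phi(\psi_P)\ge\tfrac\lambda2\,dd^c\psi_P.$$

**Proposition 5.1.** *As $Y\to\infty$, the following hold.*

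*i. The $L^2$ metric on cusp forms tends to the Petersson metric, and $\sum_{m\bmod V}|e_{Z_Y}(m)-e_{C_\varepsilon}(m)|\to0$.*

*ii. With the densities pushed forward to the orthants,*
$$T(\bar X_Y)-T(X,\kappa)=\sum_{\rm cusps}\int_{C_\varepsilon/V}(\tau_{Z_Y}-\tilde\tau)+o(1).$$

*Proof.* i. Apply Lemma 3.2 with $\varphi^\flat=\Phi(\psi_P)$, and also to the Petersson potential. For both metrics, the region $\sigma\ge2s$ carries a fraction
$$O\big(\exp(-c(e^{2s}|{\rm Nm}\,m|)^{1/g})\big)$$
of the squared norm of $\chi^m$. This gives the second claim. The first follows by Parseval's formula, since the Fourier coefficients of a cusp form grow polynomially in $|{\rm Nm}\,m|$.

ii. We use two further models of a cusp. The first, $W^\Phi$, is $W_\varepsilon$ with the potential $\Phi(\psi_B)$. The second, $Z^1_Y$, is the capped datum of §3.4 with $\lambda$ replaced by $\lambda_1$ and $w=0$.

*The geometry of the caps is bounded by a power of $Y$.* In the variable $Y\mu$, the metric multiplied by $Y$ lives on a fixed symplectic toric manifold. Its Hessian is $H+(Y-1)S$, where $H$ is the Hessian for $Y=1$ and $S\geq0$ is smooth. The inverse Hessian is
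$$H^{-1}-(Y-1)H^{-1}S\big(1+(Y-1)H^{-1}S\big)^{-1}H^{-1}.$$
The matrix $H^{-1}$ is smooth up to the boundary, and it carries the angular forms to smooth forms. The matrix in parentheses has determinant at least one. So in fixed Darboux charts the metric and its derivatives are $O(Y^C)$. So is its inverse, by compatibility with the symplectic form.

*The gaps are uniform.* Put $\rho=-\lambda_1\sum p_i\log|s_i|^2$. Where $\rho>1$, some $|s_i|^2\asymp Y\ell_i$ is at most $e^{-cY/s^3}$. Hence the integral of $e^\rho$ over $\{\rho>1\}$ is $O(e^{-cY/s^3})$ on each cell. The local elliptic constants are $O(Y^C)$, so the hypothesis of Lemma 2.2 holds with bounded $A$. Thus $\bar X_Y$ and $Z_Y$ have gap $c$, while $Z_Y^1$ and $V\backslash Z^1_Y$ have gap $c\lambda_1$. The data $W^\Phi$ and $V\backslash W^\Phi$ have gap $c$ by the Nakano inequality.

*Comparison.* We apply Lemma 2.1 with layers at $\sigma\approx\sigma_0,\ \frac32s,\ \frac72s,\ \frac92s$. These layers are $s^C$-tame, and modulo $V$ they are covered by boundedly many balls. Each replacement in the following table therefore has an integrated error $\mathcal O(s^Ce^{-cs})$.

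| Region | On the modular variety | On the cover, modulo $V$ |
|---|---|---|
| $\sigma\le s$ | $\bar X_Y$ by $X$ | $Z_Y$ by $W_\varepsilon$ |
| $s\le\sigma\le4s$ | $\bar X_Y$ by $V\backslash W^\Phi$ | $Z_Y$ by $W^\Phi$ |
| $\sigma\ge4s$ | $\bar X_Y$ by $V\backslash Z^1_Y$ | $Z_Y$ by $Z^1_Y$ |

Likewise we replace $X$ by $V\backslash W_\varepsilon$ where $\sigma\ge s$.

By Lemma 4.3 i, passing from $W_\varepsilon$ or $W^\Phi$ to its quotient does not change the integrals. On $Z_Y^1$, a unit $\gamma\ne1$ moves every point by at least $c\,|\log\gamma|$. So by (2.1)
$$|\theta_{V\backslash Z^1_Y}-\theta_{Z^1_Y}|\le Y^Ce^{-c(\lambda_1t+1/t)}=\mathcal O\big(Y^Ce^{-c's^{3/2}}\big),$$
and this bound tends to zero. Adding up the regions,
$$\Theta_{\bar X_Y}-\Theta_X=\sum_{\rm cusps}\int_{C_\varepsilon/V}(\theta_{Z_Y}-\theta_{W_\varepsilon})+\mathcal O(\epsilon_Y),\qquad\epsilon_Y\to0.$$
By Lemma 4.3 ii we may replace $\theta_{W_\varepsilon}$ by $\tilde\theta$. Now apply $\mathcal M$, which commutes with the integral by Proposition 3.3. ∎

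**5.3. The identity of Quillen metrics.** Let $\mathbf h$ be a choice of smooth metrics on $\bar X$ as in §4.1. Let ${\rm RR}(\mathbf h)$ denote the right side of (1.1), and ${\rm RR}(\infty)$ the right side of Theorem 1.2.

By (4.1), the difference ${\rm RR}(\mathbf h)-{\rm RR}(\infty)$ is a sum of integrals over $X$ and of arithmetic intersection numbers on the toric varieties $D_i$. We compute the latter on the toric schemes over $\mathbb Z$. The difference is then a real number, defined without a model of $\bar X$. Put
$$\mathfrak d=\log\frac{\|\cdot\|_{L^2,\mathbf h}}{\|\cdot\|_{\rm Pet}}+\tfrac12\big(T(\mathbf h)-T(X,\kappa)\big)+{\rm RR}(\mathbf h)-{\rm RR}(\infty),$$
where the norms are taken on the determinant of the space of cusp forms. The higher cohomology of $K\otimes\omega^\kappa$ on $\bar X$ vanishes, by Kawamata–Viehweg. By the anomaly formula of Bismut–Gillet–Soulé [BGS], $\mathfrak d$ is independent of $\mathbf h$.

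**Theorem 5.2.** *The real number $\mathfrak d$ is zero.*

*Proof.* Let $\mathbf h_Y$ consist of the metrics of §§3.4, 4.2 and 5.2. We claim that
$$\widehat{\deg}\big(e^{\bar L_0}{\rm Td}^A(\bar\Omega(\log D))\big)-{\rm RR}(\infty)=\sum_{\rm cusps}\int_{C_\varepsilon/V}(\nu_P-\nu_B)+o(1).\tag{5.2}$$
Write $\bar L_\infty$ for the class of the Petersson metric. We treat separately the terms coming from ${\rm Td}^A-1$ and from $1$.

*The terms from ${\rm Td}^A-1$.* The smooth and singular Todd classes differ by $a(\gamma_P-\gamma_B)$. To see this, vary the $f_j$ linearly from one metric to the other. Modulo ${\rm Im}\,\partial+{\rm Im}\,\bar\partial$, the derivative of $\gamma$ is $\sum\dot f_j\,(\partial_j{\rm Td})(dd^cf)$, which is the derivative of the Bott–Chern form. The integrations by parts involve only $V$-invariant log-log forms, and these have no residues along $D$ [BKK1].

Next, $e^{\bar L_0}-e^{\bar L_\infty}$ is represented by cycles in $D$ and currents supported in the cusps. There the smooth class ${\rm Td}^A-1$ acts as $a(\gamma_P)$. The $R$-genus plays no role, since $\Omega(\log D)$ is trivial on each $D_i$. By Stokes' formula, these terms contribute exactly
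$$\tfrac12\int\big(\gamma_P\wedge e^{\lambda dd^c\psi_P}-\gamma_B\wedge e^{\lambda dd^c\psi_B}\big)$$
to the left side of (5.2). They make the same contribution to the right side.

*The remaining terms tend to zero on both sides.* On the right, $u_P$ and $u_B$ differ only on a region of volume $O(Y^{-g})$, and their integrals there are $O(sY^{-g})$.

On the left we must estimate $\bar L_0^{g+1}-\bar L_\infty^{g+1}$. Let $\bar L_1$ have as potential $\varphi_1$ a regularized maximum of $\lambda\psi_B$ and $-\lambda(5s-C)$. Choose $C$ so that $\varphi_1$ is constant on the slabs. The Petersson metric has finite energy [BF], and homogeneity under dilations of $\eta$ gives $\bar L_1^{g+1}-\bar L_\infty^{g+1}=O(Y^{-g})$. Now
$$\bar L_0^{g+1}-\bar L_1^{g+1}=\sum_j(\bar L_0-\bar L_1)\,\bar L_0^j\bar L_1^{g-j}.$$

The first factor is the divisor $-\sum b_iD_i$, with Green function $\lambda\psi_P-\varphi_1$. This function is supported in $\{\sigma\ge5s-C'\}$, and is $O(1+\sum b_i|\log|s_i||)$. On that region the mixed Monge–Ampère measures have mass $O(Y^{-g})$. On the slabs they vanish unless $j=g$, in which case the measure is a multiple of $d\mu$. Moreover $b_i=O(1/Y)$, and the heights of the $D_i$ are $O(sY^{1-g})$ by the toric height formula. So the sum is $O(sY^{-g})$, and (5.2) follows.

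*Conclusion.* Combining (4.1), (5.2) and Proposition 5.1, we find
$$\mathfrak d=\sum_{\rm cusps}\Big(\sum_{i\bmod V}c_i+\int_{C_\varepsilon/V}\big(\tfrac12(\tau_{Z_Y}-\tilde\tau)+\nu_P-\nu_B+\alpha\big)\Big)+o(1).$$
For fixed $Y$, apply Theorem 4.2 to each group of $2^g$ cusps. It shows that the sum over the cusps equals
$$\lim_{r\to\infty}\sum_{\rm cusps}\Big(\sum_{m\bmod V}\xi_r(m/\lambda)\,e_{Z_Y}(m)-\lambda^g\!\int_{C_\varepsilon/V}\xi_r\,e_{C_\varepsilon}(\lambda\mu)\,d\mu\Big).$$
By Lemma 4.3 iii this limit is $\sum_{\rm cusps}\sum_{m\bmod V}(e_{Z_Y}(m)-e_{C_\varepsilon}(m))$. That sum tends to zero as $Y\to\infty$, by Proposition 5.1 i. Since $\mathfrak d$ does not depend on $Y$, it vanishes. ∎

*Proof of Theorem 1.2.* Both sides are unchanged when the fans are refined. We may therefore take for $\mathcal X$ the model with the fans of §5.2.

After adjoining roots of unity, the completion of $\mathcal X$ along $D$ is a quotient of the standard formal toric scheme. At each complex embedding, this identification is given by the Fourier coordinates up to roots of unity [Ra, Dim, Dia]. So the intersection numbers on the $D_i$ used to define $\mathfrak d$ agree with those on $\mathcal X$.

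Apply (1.1) to $\mathcal X$ over $\mathbb Z[1/N]$, with smooth metrics $\mathbf h$. It shows that the difference between the two sides of Theorem 1.2 is the class of $\mathfrak d$, which is zero by Theorem 5.2. ∎
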